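\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\lo}{\mathrm{lo}}
\newcommand{\hi}{\mathrm{hi}}
\newcommand{\rank}{\mathrm{rank}}
\newcommand{\sgn}{\mathrm{sign}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}

\title{Pseudorandomness and Fourier Growth Bounds\\ for Read-$k$ Branching Programs of Constant Width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator with seed length $\mathrm{polylog}(n/\eps)$ for oblivious branching programs of constant width that read each of their $n$ input bits a constant number of times, in an arbitrary and unknown order. Polylogarithmic seeds were known for read-once programs. With two or more reads, the best previous bound was $n^{1/2+o(1)}$, due to Impagliazzo, Meka, and Zuckerman (FOCS '12). For permutation programs and constant error, our seed length is $\tilde O(\log n)$.

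The generator rests on a Fourier growth bound that does not need the read-once assumption. If $f:\pmo^n\to\pmo$ is computed by an oblivious read-$k$ program of width $w$, then, for all $t\ge1$,
\[
\max_{s\in[-1,1]^n}\Big|\sum_{|S|=t}\widehat f[S]\prod_{i\in S}s_i\Big|\le (2t\log n)^{Ct},
\]
where $C$ depends only on $k$ and $w$.
\end{abstract}

\section{Introduction}

\subsection{Pseudorandom Generators for Branching Programs}

An oblivious branching program of width $w$ keeps a state in $[w]=\{1,\dots,w\}$. At each step it reads an input bit, whose index is fixed in advance, and updates its state. It is \emph{read-$k$} if no bit is read more than $k$ times. A generator $G$ \emph{fools} a function $f:\pmo^n\to\pmo$ with error $\eps$ if the expectations of $f$ on the output of $G$ and on a uniform string differ by at most $\eps$.

The theory of such generators is largely a theory of read-once programs. Nisan \cite{Nisan} and Impagliazzo, Nisan, and Wigderson \cite{INW} obtained seed length $O(\log^2 n)$ when the reading order is known. The search for methods that do not depend on the order \cite{BPW,IMZ,RSV} led Steinke, Vadhan, and Wan \cite{SVW} to seed length $\tilde O(\log^3n)$ for width $3$ in any order. Chattopadhyay, Hatami, Reingold, and Tal \cite{CHRT} obtained a polylogarithmic seed for every constant width. Forbes and Kelley \cite{FK} reduced it to $\tilde O(\log^2 n)$, and gave seed length $O(\log^3 n)$ for polynomial width. For width $3$ and constant error, Meka, Reingold, and Tal \cite{MRT} reached $\tilde O(\log n)$.

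These analyses cut the program at some step and use the fact that the two sides depend on disjoint variables. That fact fails as soon as bits may be read twice. For example, a program may scan a square array by rows and then by columns. The known bounds reflect this. When the reading order is given, Gurjar and Volk \cite{GV} fool read-$k$ programs of polynomial width with seed length $\tilde O(n^{1-1/2^{k-1}})$, and Doron and Lang \cite{DL} have since improved their bounds. When the order is unknown, the best result we know of for constant width and $k\ge2$ is the generator of Impagliazzo, Meka, and Zuckerman \cite{IMZ} for general programs, which has seed length $n^{1/2+o(1)}$ in this setting.

We show that a polylogarithmic seed suffices.

\begin{theorem}[Main Result]\label{thm:prg}
For all $k$ and $w$ there is a constant $C$ such that, for all $n\ge2$ and $\eps\in(0,1/2]$, there is an explicit generator with seed length
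\[
\big(\log(n/\eps)\big)^{C}
\]
that fools every oblivious, read-$k$, width-$w$ branching program with error $\eps$, whatever its reading order. For permutation programs, seed length $O\big(\log(n/\eps)\cdot(\log\log n+\log(1/\eps))^{C}\big)$ suffices.
\end{theorem}

A \emph{permutation} program is one in which every update permutes the states. \emph{Explicit} means computable in time polynomial in $n$ and $\log(1/\eps)$. If the number of reads may be polynomial, then permutation programs of width $5$ already compute all of $\mathrm{NC}^1$ \cite{Barrington}, so Theorem \ref{thm:prg} cannot be extended that far without new circuit lower bounds.

The theorem covers any Boolean function of a constant number of constant-width read-once programs, each with its own order. It also covers read-$k$ $\mathrm{ACC}^0$.

\begin{corollary}\label{cor:acc}
Fix $k$, $d$, and $m\ge2$. There is an explicit generator with seed length $\mathrm{polylog}(n/\eps)$ for depth-$d$ formulas with unbounded fan-in $\mathrm{AND}$, $\mathrm{OR}$, and $\mathrm{MOD}_m$ gates and negations, in which each variable labels at most $k$ leaves.
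\end{corollary}

Indeed, a program of width $m^d$ can read the leaves from left to right while storing the partial value of each gate above the current leaf. The case $k=1$ is due to Gavinsky, Lovett, and Srinivasan \cite{GLS}. For prime powers $m$, the recent work of Chattopadhyay et al.~\cite{CHLLTV} handles polynomial-size circuits with no bound on reads. Corollary \ref{cor:acc} allows every modulus.

\subsection{Fourier Growth of Read-$k$ Programs}

Write $f(x)=\sum_{S\subseteq[n]}\widehat f[S]\,x^S$, where $x^S=\prod_{i\in S}x_i$. We use two measures of the $t^{\text{th}}$ level of this expansion:
\[
L^t(f)=\sum_{|S|=t}\big|\widehat f[S]\big|
\qquad\text{and}\qquad
M^t(f)=\max_{s\in[-1,1]^n}\Big|\sum_{|S|=t}\widehat f[S]\,s^S\Big|\;\le\;L^t(f).
\]
Reingold, Steinke, and Vadhan \cite{RSV} proved $L^t(f)\le(2w^2)^t$ for regular read-once programs, a class that includes read-once permutation programs. They conjectured that $L^t(f)\le n^{O(1)}(\log n)^{O(t)}$ for all read-once programs of constant width. This was proved for width $3$ in \cite{SVW}, and in general in \cite{CHRT}, with the bound $O(\log n)^{(w-2)t}$.

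Chattopadhyay, Hatami, Hosseini, and Lovett \cite{CHHL} showed that such bounds give a generator for any class closed under restrictions. Chattopadhyay, Gaitonde, Lee, Lovett, and Shetty \cite{CGLLS} showed that bounds on $M^t$ are enough. Our main technical result supplies these bounds for read-$k$ programs.

\begin{theorem}[Fourier Growth of Read-$k$ Programs]\label{thm:growth}
For all $k$ and $w$ there is a constant $C$ such that the following holds. If $f:\pmo^n\to\pmo$ is computed by an oblivious, read-$k$, width-$w$ branching program, then $M^t(f)\le(2t\log n)^{Ct}$ for all $t\ge1$.
\end{theorem}

For permutation programs we bound the larger measure, with no dependence on $n$.

\begin{theorem}\label{thm:perm}
If the program in Theorem \ref{thm:growth} is a permutation program, then $L^t(f)\le(Ct)^{Ct}$ for all $t\ge1$, where $C$ depends only on $k$ and $w$.
\end{theorem}

We also bound the larger measure for general programs at every fixed level.

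\begin{theorem}\label{thm:low}
For $f$ as in Theorem \ref{thm:growth}, $L^t(f)\le C'(\log n)^{k(w-1)t}$, where $C'$ depends only on $k$, $w$, and $t$.
\end{theorem}

The case $t=1$, together with Lemma \ref{lem:recenter} below, extends the Coin Theorem of Brody and Verbin \cite{BV} and Steinberger \cite{Steinberger} to read-$k$ programs. They distinguish coins of bias $\beta$ from fair coins with advantage only $O(\beta\log^{k(w-1)}n)$.

\subsection{Techniques}

The \emph{rank} of a piece of a program, on a given input, is the number of states in the image of the map that it computes. A long AND has a piece that can keep its rank although it contains many opportunities to lose rank. We call a program \emph{tame} if it has no such piece. Permutation programs are tame. So is the usual program for the inner product function, even though it discards information all the time.

We first show that a suitable random restriction makes any program tame. We cut the program into chunks, colour the chunks periodically, and keep alive only the variables that are read in a few chosen colours. This adapts the interwoven restrictions of \cite{Steinberger,SVW}. The goal here is tameness instead of smaller width, and we treat one rank at a time.

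The heart of the proof is that tame read-$k$ programs have small Fourier mass. Among any $m$ variables there are $m^{\Omega(1)}$ on which the program behaves like a read-once program, as in \cite{AFSSV,GV}. Summing a read-once bound over such sets would lose a polynomial factor. We prove instead that one variable in the set has \emph{exponentially} small effect, and this can be summed. A Ramsey argument shows that tame programs have no rare events. An extremal choice of scale then produces many stretches of the program, each of which has a constant chance of erasing the effect of that variable. The stretches share variables, but each variable meets at most $k$ of them, and this suffices for concentration.

Each restriction controls only one class of variables, whereas a Fourier coefficient may involve several classes. To finish, we give each class its own bias. The expectation of $f$ is then close to a low-degree polynomial in each bias separately, and polynomial interpolation bounds the mixed derivatives.

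\subsection{Organization}

Section \ref{sec:prelim} fixes notation. Section \ref{sec:fourier} proves Theorems \ref{thm:growth} and \ref{thm:perm}, and Section \ref{sec:prg} derives Theorem \ref{thm:prg} from them. Theorem \ref{thm:low} is proved in Appendix \ref{app:low}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge2$, $w\ge2$, and $\log$ has base $2$. Constants may depend on $k$ and $w$.

\subsection{Branching Programs}

A width-$w$ \textbf{program} $B$ is a sequence of \textbf{layers}. A layer reads one variable $x_i\in\pmo$ and applies one of two maps $[w]\to[w]$, according to its value. We also allow layers that read nothing and apply a fixed map. These arise when we \textbf{restrict} $B$ by fixing some variables. The program is \textbf{read-$k$} if each variable is read by at most $k$ layers. Since fixed layers can be merged with their neighbours, we may assume that it has at most $kn$ layers. This bound is preserved by restrictions, and it is used only in Proposition \ref{prop:restrict}.

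For a nonempty interval $I$ of layers, the \textbf{subprogram} $B_I$ computes a map $B_I[x]:[w]\to[w]$ by applying its layers in order. We write $B[x]$ for the map computed by all of $B$. We say that $B$ \textbf{computes} $f:\pmo^n\to\pmo$ if $B[x]$ determines $f(x)$. This includes the usual convention with a start state and accepting states. A restriction of $f$ is still regarded as a function of $n$ variables.

The \textbf{rank} of a map is the size of its image. Put
\[
\lo(I)=\min_x\rank\,B_I[x],\qquad \hi(I)=\max_x\rank\,B_I[x].
\]
Enlarging $I$ cannot increase either quantity. Restricting $B$ cannot decrease $\lo(I)$ or increase $\hi(I)$.

\subsection{Fourier Analysis}

We identify $f$ with the multilinear polynomial $\sum_S\widehat f[S]x^S$. For $y\in[-1,1]^n$, let $\mu_y$ be the product distribution on $\pmo^n$ with mean $y$. Then $f(y)=\E_{x\sim\mu_y}f(x)$. For $s\in[-1,1]^n$, define
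\[
f^{(t)}(y;s)=\frac1{t!}\,\frac{d^t}{d\alpha^t}f(y+\alpha s)\Big|_{\alpha=0}.
\]
Thus $M^t(f)=\max_s|f^{(t)}(0;s)|$. If $|f|\le1$ on $\pmo^n$, then $M^t(f)\le L^t(f)\le n^t$.

\begin{lemma}[\cite{CHHL,CGLLS}]\label{lem:recenter}
If every restriction $g$ of $f$ has $M^t(g)\le A$, then $|f^{(t)}(y;s)|\le2^tA$ for all $y\in[-\frac12,\frac12]^n$ and $s\in[-1,1]^n$.
\end{lemma}
\begin{proof}
Obtain $g$ by independently leaving each $x_i$ free with probability $1/2$, and otherwise fixing it to a random bit of mean $2y_i$. Multilinearity gives $f(y+\alpha s)=\E_g\,g(2\alpha s)$. Compare the coefficients of $\alpha^t$.
\end{proof}

\subsection{Read-$k$ Families}

We use the following special case of the tail bound of Gavinsky, Lovett, Saks, and Srinivasan.

\begin{lemma}[\cite{GLSS}]\label{lem:tail}
Consider $N$ events, each of probability at least $\gamma$, that are determined by independent random variables. Suppose that each variable affects at most $k$ of the events. Then the probability that at most $\gamma N/2$ of them occur is at most $\exp(-\gamma^2N/2k)$.
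\end{lemma}

\section{Fourier Analysis of Read-$k$ Branching Programs}\label{sec:fourier}

This section proves Theorems \ref{thm:growth} and \ref{thm:perm}. The following notion organizes the argument.

\begin{definition}
A program is \textbf{$D$-tame at rank $r$} if no interval $I$ with $\hi(I)\ge r$ contains more than $D$ disjoint intervals $J$ with $\lo(J)<r$. It is \textbf{$D$-tame} if this holds at every rank.
\end{definition}

Tameness at a given rank passes to subprograms and restrictions, and it is unaffected by appending identity layers. Every program is $0$-tame at rank $1$ and at ranks above $w$. Permutation programs are $0$-tame.

Part 1 makes a program tame by restriction, and Part 2 bounds the Fourier mass of tame programs. Both parts use the next proposition. Its proof, in Steps 1 and 2 of Section \ref{sec:part2}, does not depend on Part 1.

\begin{proposition}[No Rare Events]\label{prop:gap}
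For all $k$, $w$, $D$, and $d$ there is $\gamma>0$ with the following property. Let $B^1,\dots,B^d$ be $D$-tame, read-$k$, width-$w$ programs on a common set of variables, of any size, and let
\[
F(x)=(B^1[x],\dots,B^d[x]).
\]
If all $|y_i|\le1/2$, then every value that $F$ attains has probability at least $\gamma$ under $\mu_y$.
\end{proposition}

\subsection{Part 1 -- Taming by Random Restriction}\label{sec:part1}

\begin{proposition}\label{prop:restrict}
Let $2\le r\le w$, let $D,q\ge1$ be integers, and let $\delta\in(0,1)$. Let $B$ be a read-$k$, width-$w$ program that is $D$-tame at every rank above $r$. The layers of $B$ can be coloured with $m$ colours, where
\[
q\le m\le q+O_{k,w,D}(\log(n/\delta)),
\]
so that the following holds. Let $A$ be a set of at most $q$ colours, let $V$ be a set of variables that are read only by layers with colours in $A$, and let $y\in[-\frac12,\frac12]^n$. If the variables outside $V$ are fixed at random according to $\mu_y$, then with probability at least $1-\delta$ the resulting program is $4q$-tame at rank $r$.
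\end{proposition}

\begin{proof}
Cut $B$ into \textbf{chunks} from left to right, always taking the shortest interval $J$ with $\lo(J)<r$. There may be a final remainder with $\lo\ge r$. By construction,
\begin{equation}\label{eq:last}
\text{every interval $J$ with $\lo(J)<r$ contains the last layer of some chunk.}
\end{equation}
It follows that each chunk is $1$-tame at every rank up to $r$. It is $D$-tame at the higher ranks by assumption. By Proposition \ref{prop:gap} with $d=1$, each chunk has rank less than $r$ with probability at least $\gamma=\gamma(k,w,D,1)$ under $\mu_y$.

Let $m=q+\lceil(2k/\gamma^2)\ln(kn/\delta)\rceil$. Call the chunks and the remainder \textbf{pieces}, and give all layers of the $i^{\text{th}}$ piece the colour $i\bmod m$. Group the pieces into consecutive \textbf{periods} of $m$ pieces each, the last period possibly being shorter. A piece is \textbf{live} if its colour is in $A$.

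Every period except the last contains at least $m-q$ chunks that are not live. These chunks read no variable of $V$, so the restriction determines their maps. Each variable affects at most $k$ of them. By Lemma \ref{lem:tail}, one of them receives rank less than $r$, except with probability $\delta/kn$. There are at most $kn$ periods, so with probability at least $1-\delta$ this happens in every period except the last. Fix such a restriction.

Let $I$ have $\hi(I)\ge r$ in the restricted program. Then $I$ contains no whole period other than possibly the last. So it meets at most two periods, and hence at most $2q$ live pieces.

Now let $J\subseteq I$ have $\lo(J)<r$ in the restricted program. Since $\hi(J)\ge r$, the map computed by $J$ is not constant, so $J$ meets a live piece $P$. Also $\lo(J)<r$ in the original program, so $J$ contains the last layer of some chunk, by \eqref{eq:last}. Being an interval, $J$ must contain either the last layer of $P$ or the layer just before $P$. At most $4q$ layers arise in this way, so $I$ contains at most $4q$ disjoint such intervals.
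\end{proof}

\subsection{Part 2 -- Mixing in Tame Programs}\label{sec:part2}

\begin{proposition}\label{prop:tame}
For all $k$, $w$, and $D$ there is a constant $C$ such that every $f$ computed by a $D$-tame, read-$k$, width-$w$ program has $L^t(f)\le(Ct)^{Ct}$ for all $t\ge1$.
\end{proposition}

Since permutation programs are tame, this includes Theorem \ref{thm:perm}. We deduce the proposition from the following lemma.

\begin{lemma}[Absorption]\label{lem:absorb}
For all $k$, $w$, and $D$ there are constants $c,C_0>0$ such that the following holds for $f$ as in Proposition \ref{prop:tame}. Every nonempty set $H\subseteq[n]$ contains an index $j$ such that
\[
\big|\widehat f[S]\big|\le C_0\,2^{|S|}\exp(-|H|^c)\qquad\text{for all } S\ni j.
\]
\end{lemma}

\begin{proof}[Proof of Proposition \ref{prop:tame}]
Apply the lemma to $[n]$ and call the resulting index $j_n$. Remove it and repeat, obtaining $j_{n-1},\dots,j_1$. At most $m^{t-1}$ sets of size $t$ have $j_m$ as their last element in the order $j_1,\dots,j_n$. Therefore
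\[
L^t(f)\le C_0\,2^t\sum_{m\ge1}m^{t-1}e^{-m^c}\le C_0\,2^{t+1}\Big(\frac{t+1}{c}\Big)^{(t+1)/c}.
\]
Here we used $v^ae^{-v}\le a^a$ with $v=m^c$ and $a=(t+1)/c$, and $\sum_m m^{-2}\le2$.
\end{proof}

It remains to prove Proposition \ref{prop:gap} and Lemma \ref{lem:absorb}. The plan has three steps.
\begin{enumerate}
\item Find, inside any large set of variables, a large subset on which the program is a read-once product in a finite monoid.
\item Use this to show that no value of a tame program is attained at just one point of a large subcube. This implies Proposition \ref{prop:gap}.
\item Combine the first two steps to prove Lemma \ref{lem:absorb}.
\end{enumerate}

\subsubsection*{Step 1.}

The next lemma is a variant of the decompositions of read-$k$ sequences in \cite{AFSSV,GV}.

\begin{lemma}\label{lem:sweeps}
Suppose that a sequence of layers is divided into intervals. Let $H$ be a set of variables, each read at least once in every interval and at most $K$ times in all. If $|H|$ is large enough in terms of $K$, then there is a set $\Gamma\subseteq H$ with $|\Gamma|\ge|H|^{27^{-K}}$, a numbering of $\Gamma$ by $1,\dots,|\Gamma|$, and a refinement of the division into at most $K$ intervals, called \textbf{sweeps}, with the following property. Each sweep can be cut into $|\Gamma|$ intervals, called \textbf{windows} and indexed by $\Gamma$, such that window $j$ reads no variable of $\Gamma$ other than $j$, and the windows appear in increasing or in decreasing order of $j$.
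\end{lemma}

\begin{proof}
We shrink $H$ and refine the division, always keeping each remaining variable read in every interval. Thus there are never more than $K$ intervals. The \emph{span} of a variable in an interval runs from its first read there to its last. An interval is \emph{finished} if the spans in it are pairwise disjoint.

Suppose that $m$ variables remain, and take an unfinished interval. Among $m$ intervals on a line, at least $\sqrt m$ are pairwise disjoint or at least $\sqrt m$ share a point. Apply this to the spans. In the first case, keep only the corresponding variables, which finishes the interval. In the second case, at least $\sqrt m-1$ variables are read both before and after one layer and are not read by that layer. Keep these variables and cut the interval there. Every interval is finished after at most $2K-1$ such steps.

The disjoint spans now order the variables in each interval. By at most $K-1$ applications of the Erd\H{o}s--Szekeres theorem, we pass to a subset on which any two of these orders are equal or opposite. Cutting between consecutive spans gives the windows. Each of the at most $3K$ steps replaces $m$ by at least $m^{1/3}$, provided that $m$ is large.
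\end{proof}

We record the outcome algebraically. Let $\cM$ be the monoid of tuples of maps $[w]\to[w]$, with one coordinate for each sweep. In an increasing sweep, $ab$ means ``apply $a$, then $b$''. In a decreasing sweep it means ``apply $b$, then $a$''. Then $|\cM|\le w^{wK}$. Let $Y_j[x]\in\cM$ be the tuple of maps computed by the windows with index $j$. For an interval $P\subseteq\Gamma$, let $Y_P=\prod_{j\in P}Y_j$, in increasing order. We have three facts.
\begin{itemize}
\item[(i)] $Y_j[x]$ depends on no variable of $\Gamma$ other than $j$.
\item[(ii)] Each coordinate of $Y_P[x]$ is the map computed by an interval of layers, namely the union of the windows indexed by $P$ in that sweep.
\item[(iii)] $Y_\Gamma[x]$ determines the map computed by each interval of the original division.
\end{itemize}

\subsubsection*{Step 2.}

Write $x^{\oplus T}$ for $x$ with the bits in $T$ flipped. Our use of Ramsey's theorem follows the approach of Barrington and Straubing \cite{BS} to lower bounds for bounded-width programs.

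\begin{lemma}\label{lem:flip}
There is $m=m(k,w,D,d)$ such that the following holds for $F$ as in Proposition \ref{prop:gap}. For every $x$ and every set $H$ of $m$ variables, some nonempty $T\subseteq H$ has $F(x^{\oplus T})=F(x)$.
\end{lemma}

\begin{proof}
Append identity layers where necessary, so that each $B^i$ reads every variable of $H$. Apply Lemma \ref{lem:sweeps} with $K=dk$ to the concatenation of the programs, divided into $B^1,\dots,B^d$. Each sweep lies within one program. Put $a_j=Y_j[x]$ and $b_j=Y_j[x^{\oplus\{j\}}]$. By (i), for $T\subseteq\Gamma$, the element $Y_j[x^{\oplus T}]$ equals $b_j$ if $j\in T$ and $a_j$ otherwise.

Colour each pair $i<j$ in $\Gamma$ with
\[
(a_ia_{i+1}\cdots a_{j-1},\;\;b_ia_{i+1}\cdots a_{j-1})\in\cM^2.
\]
Let $R=\max\{2D+2,\,w!+1\}$. If $m$ is large enough, Ramsey's theorem gives $j_0<\dots<j_R$ whose pairs all have the same colour $(e,u)$. Considering $j_0,j_1,j_2$ shows that $ee=e$ and $ue=u$. Hence $h=eu$ satisfies $h=ehe$ and $h^p=eu^p$ for all $p\ge1$. Let $P_l=[j_{l-1},j_l)$.

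Fix a sweep $\sigma$, and let $r$ be the rank of the coordinate $e_\sigma$. In this sweep, the interval of layers corresponding to $P_1\cup\dots\cup P_R$ computes $e_\sigma$ on input $x$, so it has $\hi\ge r$. It contains the $D+1$ disjoint intervals corresponding to $P_{2l-1}\cup P_{2l}$, for $1\le l\le D+1$. The $l^{\text{th}}$ of these computes $h_\sigma$ when the bit $j_{2l-1}$ of $x$ is flipped. Tameness therefore forces $\rank\,h_\sigma\ge r$. Since $h_\sigma=e_\sigma h_\sigma e_\sigma$, the map $h_\sigma$ permutes the image of $e_\sigma$, and so $h_\sigma^{w!}=e_\sigma$.

This holds in every sweep, so $eu^{w!}=e$. Take $T=\{j_1,\dots,j_{w!}\}$. The product over $P_1\cup\dots\cup P_{w!+1}$ equals $e$ on input $x$, and it equals $eu^{w!}=e$ on input $x^{\oplus T}$. The other factors of $Y_\Gamma$ are unchanged. By (iii), $F(x^{\oplus T})=F(x)$.
\end{proof}

To pass from this lemma to probabilities we count forced coordinates, as in the coding lemma of Paturi, Pudl\'ak, and Zane \cite{PPZ}.

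\begin{proof}[Proof of Proposition \ref{prop:gap}]
Let $X$ be a nonempty level set of $F$. For $x\in X$, call a coordinate $i$ \emph{forced} if no point of $X$ agrees with $x$ before $i$ and differs from it at $i$. If $T$ is a nonempty set of forced coordinates, then $x^{\oplus T}\notin X$, as we see by looking at the least element of $T$. By Lemma \ref{lem:flip}, fewer than $m$ coordinates are forced.

Sample a point of $X$ one coordinate at a time. If both values of the next coordinate can be extended to a point of $X$, choose between them according to $\mu_y$. Otherwise take the only value that can. Under $\mu_y$ each bit takes each value with probability at least $1/4$, so this process outputs any given $x\in X$ with probability at most $4^m\mu_y(x)$. Summing over $X$ gives $\mu_y(X)\ge4^{-m}$.
\end{proof}

\subsubsection*{Step 3.}

We need a measure of mixing that can only improve when a stretch of the program is lengthened at either end. For $R\subseteq\cM$, say that $\omega,\omega'\in\cM$ \textbf{meet under $R$} if $\omega a=\omega'a'$ for some $a,a'\in R$. Let $\kappa(R)$ be the largest size of a subset of $\cM$ in which no two distinct elements meet under $R$. The case $\kappa(R)=1$ corresponds to Hajnal's scrambling condition for Markov chains \cite{Hajnal}.

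Enlarging $R$ cannot increase $\kappa(R)$. Moreover, for nonempty sets $R_1,R_2,R_3$,
\begin{equation}\label{eq:mono}
\kappa(R_1R_2R_3)\le\kappa(R_2).
\end{equation}
Indeed, if no two of $\omega_1,\dots,\omega_p$ meet under $R_1R_2R_3$, and $a\in R_1$, then $\omega_1a,\dots,\omega_pa$ are distinct and no two of them meet under $R_2$.

\begin{proof}[Proof of Lemma \ref{lem:absorb}]
By choosing $C_0$ large, we may assume that $|H|$ is large. Append identity layers where necessary, so that the program reads every variable of $H$. Apply Lemma \ref{lem:sweeps} with $K=k$, and put $W=w^{wk}\ge|\cM|$. Write the input as $(z,\xi)$, where $\xi$ consists of the variables in $\Gamma$. Both $z$ and $\xi$ are uniform. For an interval $P\subseteq\Gamma$, define
\[
R_P(z)=\{Y_P[z,\xi]:\xi\in\pmo^\Gamma\},\qquad \kappa_P=\min_z\kappa(R_P(z)).
\]
By (i), $R_{P\cup P'}(z)=R_P(z)R_{P'}(z)$ when $P'$ immediately follows $P$. By \eqref{eq:mono}, enlarging $P$ cannot increase $\kappa_P$.

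\medskip\noindent\textbf{Choosing the variable.}
Let $2N+1$ be the largest odd integer with $(2N+1)^W\le|\Gamma|$. Then $N\ge|H|^{\Omega(1)}$. Start with an interval of length $(2N+1)^W$ and cut it into $2N+1$ equal parts. If some part $P$ has a larger value of $\kappa_P$ than the whole interval, move to that part and repeat. These values lie in $\{1,\dots,W\}$, so we move at most $W-1$ times.

We end with an interval $P^*$, cut into $2N+1$ nonempty \textbf{blocks}, such that $\kappa_P=\kappa_{P^*}$ for every block $P$. Call this common value $\kappa^*$. Let $j$ be any variable in the middle block.

\medskip\noindent\textbf{Many blocks are good.}
Let $\gamma=\gamma(k,w,D,kW)$ be given by Proposition \ref{prop:gap}, and put $\theta=\gamma/2\le1/2$. For a block $P$, define
\[
p_a(z)=\Pr_\xi\big[Y_P[z,\xi]=a\big],\qquad R^\theta_P(z)=\{a\in\cM:p_a(z)\ge\theta\}.
\]
Call $P$ \textbf{good} for $z$ if $\kappa(R_P^\theta(z))\le\kappa^*$. We claim that each block is good with probability at least $\theta$.

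Choose $z_0$ with $\kappa(R_P(z_0))=\kappa^*$, and list the elements of $R_P(z_0)$ as $a_1,\dots,a_W$, allowing repetitions. Let $\xi^1,\dots,\xi^W$ be independent copies of $\xi$. By (ii), the tuple
\[
\big(Y_P[z,\xi^1],\dots,Y_P[z,\xi^W]\big)
\]
is computed by at most $kW$ subprograms of our program, with some variables renamed. Each of them is $D$-tame and read-$k$. The tuple attains the value $(a_1,\dots,a_W)$, so Proposition \ref{prop:gap} gives $\E_z\prod_{l}p_{a_l}(z)\ge\gamma$. Hence, with probability at least $\theta$ over $z$, this product is at least $\theta$, and then so is each factor. For such $z$ we have $R_P(z_0)\subseteq R^\theta_P(z)$, which proves the claim.

Whether a block is good depends only on the variables read in its windows. So each variable of $z$ affects at most $k$ blocks. Call $z$ \textbf{typical} if there are at least $\theta N/2$ good blocks on each side of the middle block. By Lemma \ref{lem:tail}, $z$ is typical except with probability $2\exp(-\theta^2N/2k)$.

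\medskip\noindent\textbf{Good blocks erase the effect of $x_j$.}
Let $S\ni j$. Fix a typical $z$ and any values of the variables in $(S\cap\Gamma)\setminus\{j\}$. On each side of the middle block, at least $g=\theta N/2-|S|$ good blocks contain no variable of $S$. We call these blocks \emph{usable}. The partial products $Y_1Y_2\cdots Y_i$ form a Markov chain on $\cM$. We will show that its final distributions given $x_j=1$ and given $x_j=-1$ are at total variation distance at most $2(1-\theta)^g$. This is trivial if $g\le0$, so assume $g>0$.

Write $P^*=(i_0,i_1]$. Since $\kappa(R_{P^*}(z))\ge\kappa^*$, we can choose $\nu_1,\dots,\nu_{\kappa^*}\in\cM$, no two of which meet under $R_{P^*}(z)$. The $l^{\text{th}}$ \textbf{tube} at time $i\in[i_0,i_1]$ is the set $\nu_lR_{(i_0,i]}(z)$, understood to be $\{\nu_l\}$ at time $i_0$. At each time the tubes are nonempty. They are also pairwise disjoint, since otherwise two of the $\nu_l$ would meet. A chain that is in a tube stays in that tube until time $i_1$, whatever the value of $\xi$. In particular, elements of different tubes never meet under a block.

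Let $P$ be a usable block. At the start of $P$, any $\kappa^*+1$ distinct elements of $\cM$ include two that meet under $R^\theta_P(z)$. We apply this in two ways.
\begin{itemize}
\item Suppose that $\omega$ lies in no tube. Take $\omega$ together with one element from each tube. The pair that meets must include $\omega$. So the chain started at $\omega$ is in a tube at the end of $P$ with probability at least $\theta$.
\item Suppose that $\omega\ne\omega'$ lie in the same tube. Take them together with one element from each other tube. The pair that meets must be $\omega,\omega'$. So some element is reached from each of them with probability at least $\theta$, and the two chains can be coupled to agree at the end of $P$ with probability at least $\theta$.
\end{itemize}
Now run the two chains together until just before window $j$. By the first point, they are then in a tube, except with probability $(1-\theta)^g$. In that case they are in the same tube after window $j$. By the second point, we can couple them to agree by time $i_1$, except with probability $(1-\theta)^g$. Once they agree, we run them together. This proves the bound on the distance.

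By (iii), the final state determines $f$. So, under our conditioning, $|\E[x_jf]|\le2(1-\theta)^g$. The monomial $x^{S\setminus\{j\}}$ is constant under the same conditioning. Averaging, and using $\theta\le1/2$, we obtain
\[
\big|\widehat f[S]\big|\le2\exp(-\theta^2N/2k)+2(1-\theta)^{\theta N/2-|S|}\le4\cdot2^{|S|}\exp(-\theta^2N/2k).
\]
Since $N\ge|H|^{\Omega(1)}$ and $j$ does not depend on $S$, the lemma follows.
\end{proof}

\subsection{Bootstrapping}\label{sec:boot}

Parts 1 and 2 control derivatives in directions supported on one class of variables. The next proposition extends this control to all directions. It holds for any bounded function.

\begin{proposition}\label{prop:boot}
Let $f:\pmo^n\to[-1,1]$, let $1\le t\le n$, and put $T=\lceil30\,t\log n\rceil$. Suppose that the variables are partitioned into $Q$ classes. Let $b\ge1$, and suppose that $|f^{(T)}(y;s)|\le b^T$ whenever $y\in[-\frac12,\frac12]^n$ and $s\in[-1,1]^n$ is supported on a single class. Then
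\[
M^t(f)\le(12\,Q\,b\,T^2)^t.
\]
\end{proposition}

\begin{proof}
We use two classical facts about the supremum norm on $[-h,h]$; see \cite{Rivlin}. First, the polynomial $\Pi g$ of degree less than $T$ that interpolates a smooth function $g$ at the $T$ Chebyshev nodes satisfies
\[
\|\Pi g\|\le T\|g\|\qquad\text{and}\qquad\|g-\Pi g\|\le\frac{(2h)^T}{T!}\Big\|\frac{d^Tg}{d\alpha^T}\Big\|.
\]
Second, Markov's inequality gives $\|g'\|\le(p^2/h)\|g\|$ for a polynomial $g$ of degree at most $p$.

Let $h=1/(4b)$. Fix $s\in[-1,1]^n$ and write $s=s^1+\dots+s^Q$, with $s^a$ supported on the $a^{\text{th}}$ class. Define
\[
\Phi(\alpha_1,\dots,\alpha_Q)=f\Big(\sum_a\alpha_as^a\Big).
\]
On $[-h,h]^Q$ we have $|\Phi|\le1$ and $|\partial_a^T\Phi|/T!\le b^T$ for every $a$. The quantity $t!\,f^{(t)}(0;s)$ is a sum of $Q^t$ mixed partial derivatives of $\Phi$ at $0$, each of order $t$. It suffices to bound each of them by $(12bT^2)^t$.

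Fix one such derivative $\partial$. It involves $p\le t$ of the parameters. Set the others to zero, and call the resulting function $g$. Let $\Pi_a$ denote interpolation in the $a^{\text{th}}$ remaining parameter, and put $\tilde g=\Pi_1\cdots\Pi_pg$. On $[-h,h]^p$ we have $\|g-\Pi_ag\|\le(2hb)^T=2^{-T}$. The identity
\[
g-\tilde g=\sum_{a=1}^p\Pi_1\cdots\Pi_{a-1}(g-\Pi_ag)
\]
therefore gives
\[
\|g-\tilde g\|\le t\,T^t\,2^{-T}\le(n+T)^{-2t}.
\]
For the last inequality, note that $n+T\le32n^2$, so $\log t+3t\log(n+T)\le22\,t\log n\le T$.

In each parameter, $\tilde g$ has degree less than $T$, and $g-\tilde g$ has degree at most $n+T$. Also $\|\tilde g\|\le2$. Applying Markov's inequality $t$ times to each of these two polynomials, we get
\[
|\partial g(0)|\le2\,(T^2/h)^t+\big((n+T)^2/h\big)^t(n+T)^{-2t}\le3\,(4bT^2)^t\le(12bT^2)^t.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:growth}]
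Let $\cB_r$ be the class of read-$k$, width-$w$ programs on $n$ variables that are $4k$-tame at every rank above $r$. Each $\cB_r$ is closed under restrictions, and $\cB_w$ contains all read-$k$, width-$w$ programs. We prove by induction on $r$ that there is a constant $C_r$ such that
\[
M^t(f)\le(2t\log n)^{C_rt}\qquad\text{for all $t\ge1$ and all $f$ computed in $\cB_r$.}
\]
Programs in $\cB_1$ are $4k$-tame, so the case $r=1$ follows from Proposition \ref{prop:tame}.

Let $r\ge2$, and let $f$ be computed by $B\in\cB_r$. We may assume that $t\le n$, since otherwise $M^t(f)=0$. Put $T=\lceil30\,t\log n\rceil$. Apply Proposition \ref{prop:restrict} with $D=4k$, $q=k$, and $\delta=n^{-T}$. This colours the layers with $m=O(T\log n)$ colours. Partition the variables according to the set of colours in which they are read. There are $Q\le(m+1)^k$ classes.

Let $V$ be a class, let $s\in[-1,1]^n$ be supported on $V$, and let $y\in[-\frac12,\frac12]^n$. Let $f_z$ be the restriction obtained by fixing the variables outside $V$ according to $\mu_y$. Then $f(y+\alpha s)=\E_zf_z(y+\alpha s)$ for all $\alpha$. With probability at least $1-\delta$, the restricted program belongs to $\cB_{r-1}$, and then the induction hypothesis at level $T$ applies to all restrictions of $f_z$. In the remaining cases we use the bound $M^T\le n^T$. By Lemma \ref{lem:recenter},
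\[
|f^{(T)}(y;s)|\le2^T\big((2T\log n)^{C_{r-1}T}+\delta n^T\big)\le b^T,
\qquad\text{where } b=4(2T\log n)^{C_{r-1}}.
\]
Proposition \ref{prop:boot} now gives $M^t(f)\le(12QbT^2)^t$. Each of $Q$, $b$, and $T$ is at most a constant power of $2t\log n$. This completes the induction, and the case $r=w$ is the theorem.
\end{proof}

\section{The Pseudorandom Generator}\label{sec:prg}

The generator is the polarizing random walk of \cite{CHHL}, analysed by Taylor's theorem as in \cite{CGLLS}. Nothing in the construction is new, but we include the short analysis to make the parameters clear.

The parameters are positive integers $t$ and $b$ and a random variable $Z\in\pmo^n$ with unbiased coordinates. Operations on vectors are coordinatewise, and $\sgn(0)=1$.

\begin{quote}
\textbf{Algorithm for $G$.}
\begin{enumerate}
\item Set $\rho=1/(4b)$, $N=\lceil128\,b^2\ln(2n/\eps)\rceil$, and $y^0=0\in[-1,1]^n$.
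\item For $i=1,\dots,N$, draw a fresh copy $Z^i$ of $Z$ and set $y^i=y^{i-1}+(1-|y^{i-1}|)\cdot\rho Z^i$.
\item Output $\sgn(y^N)$.
\end{enumerate}
\end{quote}

\begin{lemma}\label{lem:walk}
Let $\mathcal F$ be a class of functions $\pmo^n\to\pmo$ that is closed under restrictions. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $M^t(f)\le b^t$ for all $f\in\mathcal F$, and $Z$ is $t$-wise independent.
\item[(b)] $L^u(f)\le b^u$ for all $f\in\mathcal F$ and $1\le u\le t$, and $|\E Z^S|\le2^{-t}$ whenever $1\le|S|\le t$.
\end{itemize}
Then $G$ fools $\mathcal F$ with error at most $N2^{1-t}+\eps/2$.
\end{lemma}

\begin{proof}
Let $f\in\mathcal F$. By Taylor's theorem and Lemma \ref{lem:recenter},
\[
\Big|f(\rho Z)-\sum_{|S|<t}\rho^{|S|}\widehat f[S]Z^S\Big|\le(2\rho b)^t=2^{-t}.
\]
The terms with $1\le|S|<t$ have total expectation zero in case (a). In case (b), their total expectation has absolute value at most $2^{-t}\sum_{u\ge1}4^{-u}$. In both cases, $|\E f(\rho Z)-f(0)|\le2^{1-t}$.

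For fixed $y\in[-1,1]^n$, the function $v\mapsto f(y+(1-|y|)\cdot v)$ is an average of restrictions of $f$. To see this, fix each $x_j$ to $\sgn(y_j)$ independently with probability $|y_j|$. So each step of the walk changes $\E f(y^i)$ by at most $2^{1-t}$.

It remains to bound the effect of rounding. In each coordinate $j$,
\[
1-|y^i_j|\le\big(1-|y^{i-1}_j|\big)\big(1-\rho Z^i_j\,\sgn(y_j^{i-1})\big).
\]
Since $\frac12(\sqrt{1+\rho}+\sqrt{1-\rho})\le1-\rho^2/8$, we obtain
\[
\E\big[1-|y^N_j|\big]\le\E\sqrt{1-|y^N_j|}\le e^{-N\rho^2/8}\le\frac{\eps}{2n}.
\]
The first partial derivatives of $f$ are bounded by $1$ on $[-1,1]^n$. So rounding changes the expectation by at most $\eps/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:prg}]
Both classes of programs are closed under restrictions. Let $\lambda=\log\log n+\log(1/\eps)\ge1$, and let $t=\lceil C_1\lambda\rceil$ for a large constant $C_1$. In both cases below we have $b\le(2t\log n)^{O(1)}$, so $\log N=O(\lambda+\log t)$ with a constant that does not depend on $C_1$. Hence $N2^{1-t}\le\eps/2$ when $C_1$ is large enough.

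For general programs, Theorem \ref{thm:growth} lets us use case (a) with $b=\lceil(2t\log n)^C\rceil$. A $t$-wise independent $Z$ can be sampled with $O(t\log n)$ bits. The seed length is $O(Nt\log n)=(\log(n/\eps))^{O(1)}$.

For permutation programs, Theorem \ref{thm:perm} lets us use case (b) with $b=\lceil(Ct)^C\rceil$. A suitable $Z$ can be sampled with $O(t+\log\log n)=O(\lambda)$ bits \cite{NN,AGHP}. Multiplying it by one uniformly random sign makes the coordinates unbiased without increasing any $|\E Z^S|$. The seed length is $O(N\lambda)=O(\log(n/\eps)\cdot\lambda^{O(1)})$.

In both cases the walk can be computed exactly, with rational arithmetic, in time polynomial in $n$ and $\log(1/\eps)$.
\end{proof}

\section{Further Work}

Our exponent $C$ grows quickly with $k$ and $w$, and we have not tried to optimize it. For $k=1$, the results of \cite{CHRT,FK} are quantitatively stronger than ours, and we do not improve any seed length for read-once programs. It would be interesting to match the bound $\tilde O(\log^2n)$ of \cite{FK} for every constant $k$.

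Theorem \ref{thm:growth} bounds $M^t$ at all levels, while the constant in Theorem \ref{thm:low} grows rapidly with $t$. We expect that $L^t(f)\le(\log n)^{O(t)}$ holds for all $t$. The interpolation in Section \ref{sec:boot} handles signs of the form $s^S$, but not arbitrary signs on the coefficients.

Finally, we do not know how to obtain a polylogarithmic seed for read-twice programs of polynomial width. Such programs compute majority, which has $M^1=\Theta(\sqrt n)$, so the analogue of Theorem \ref{thm:growth} is false for them.

\appendix

\section{Low-Order Fourier Coefficients of Read-$k$ Programs}\label{app:low}

At a fixed level we can avoid interpolation by keeping all the variables of a coefficient alive at once.

\begin{proof}[Proof of Theorem \ref{thm:low}]
Constants in this proof may depend on $k$, $w$, and $t$. Put $q=kt$ and $D=4q$. Let $\Lambda_r$ be the largest value of $L^t(f)$ over functions computed by read-$k$, width-$w$ programs that are $D$-tame at every rank above $r$. By Proposition \ref{prop:tame}, $\Lambda_1=O(1)$.

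Let $r\ge2$, and let $f$ be computed by such a program. Apply Proposition \ref{prop:restrict} with $\delta=n^{-t}$ and $y=0$. This gives $m=O(\log n)$ colours, with $m\ge q$. For each set $A$ of $q$ colours, let $V_A$ be the set of all variables that are read only in those colours. Every set $S$ of $t$ variables lies in some $V_A$.

Let $f_z$ be obtained by fixing the variables outside $V_A$ uniformly at random. For $S\subseteq V_A$ we have $\widehat f[S]=\E_z\widehat{f_z}[S]$, and so
\[
\sum_{S\subseteq V_A,\ |S|=t}\big|\widehat f[S]\big|\le\E_zL^t(f_z)\le\Lambda_{r-1}+\delta n^t=\Lambda_{r-1}+1.
\]
Summing over $A$ gives $\Lambda_r\le m^{kt}(\Lambda_{r-1}+1)$. After $w-1$ applications, $\Lambda_w=O\big((\log n)^{k(w-1)t}\big)$.
\end{proof}

\end{document}
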